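\documentclass[a4paper]{llncs}
\usepackage{times}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\bi}[1]{\overleftrightarrow{#1}}
\newcommand{\cw}{\mathrm{cw}}
\newcommand{\problem}[3]{%
\par\addvspace{0.4\baselineskip}\noindent\fbox{%
\begin{minipage}{0.96\linewidth}
\textsc{#1}\\[2pt]
\begin{tabular}{p{0.12\linewidth}p{0.82\linewidth}}
\textsl{Input:} & #2\\
\textsl{Task:} & #3
\end{tabular}
\end{minipage}}\par\addvspace{0.4\baselineskip}}

\title{Maximum Arc-Disjoint Paths Problem and Wavelength Routing Problem on Symmetric Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Maximum Arc-Disjoint Paths Problem asks to connect as many as possible of $k$ ordered pairs of vertices by arc-disjoint directed paths. On symmetric digraphs, the standard model of full-duplex networks, only polynomial approximation ratios were known. We give a randomized polynomial-time algorithm of ratio $\log^{O(1)}k$ that uses no congestion. This strengthens the theorem of Chuzhoy and Li (J. ACM, 2016) on undirected routing with congestion two.

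We also study the Wavelength Routing Problem, where all pairs have to be connected by coloured paths and paths of equal colour must be arc-disjoint. We show that on symmetric digraphs the number of colours needed exceeds the fractional load by at most a factor of $\log^{O(1)}k$. Neither bound against the fractional optimum extends to all Euler digraphs.
\end{abstract}

\section{Introduction}

For an undirected graph $G$, possibly with parallel edges, let $\bi G$ be the digraph in which each edge of $G$ is replaced by two opposite arcs. Digraphs of this form are called {\em symmetric} (or bidirected), and the connected ones are Euler. A {\em request} is an ordered pair $(s,t)$ of distinct vertices, its {\em terminals}. It is {\em routed} by a directed path from $s$ to $t$.

\problem{Maximum Arc-Disjoint Paths Problem (MADP)}
{A digraph $D$ and $k\ge 2$ requests $(s_1,t_1),\dots,(s_k,t_k)$.}
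{Route as many requests as possible by pairwise arc-disjoint paths.}

\noindent In the fractional relaxation we send $x_i\le 1$ units of flow from $s_i$ to $t_i$, with at most one unit in total on each arc, and maximize $\sum_i x_i$. We denote its optimum by $\nu^*$.

On digraphs with $m$ arcs, MADP has an $O(\sqrt m)$-approximation \cite{Kle1996}, and ratio $m^{1/2-\delta}$ is NP-hard for every $\delta>0$ \cite{GuKhRaShYa2003}. The undirected version, for edge-disjoint paths in graphs on $n$ vertices, has an $O(\sqrt n)$-approximation \cite{ChKhSh2006}. It has no $2^{O(\log^{1-\delta}n)}$-approximation unless NP has randomized quasi-polynomial algorithms \cite{ChKiNi2018}. Chuzhoy \cite{Chu2016} obtained a polylogarithmic ratio by letting a constant number of paths share an edge, and Chuzhoy and Li \cite{ChLi2016} reduced this number to two.

Symmetric digraphs are the third classical setting of the problem; see the survey \cite{Erl2006}. Here MADP is polynomial-time solvable for fixed $k$ \cite{JaPe2009}, and good ratios are known for special topologies such as trees \cite{ErJa2001}. For arbitrary symmetric digraphs, all earlier ratios we know of are polynomial. The theorem of Chuzhoy and Li does not apply, since two of their paths may traverse an edge in the same direction. The work on symmetric {\em demands} \cite{ChEnPi2018,CaSaSi2017} treats a different problem and also allows congestion. We show that the ratio for symmetric digraphs is polylogarithmic.

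\begin{theorem}\label{thm:main}
There are a constant $c$ and a randomized polynomial-time algorithm that, given an instance of MADP on a symmetric digraph, routes with high probability $\Omega(\nu^*/\log^c k)$ requests by arc-disjoint paths.
\end{theorem}

Arc-disjoint paths in $\bi G$ use each edge of $G$ at most twice. Hence Theorem \ref{thm:main} contains the result of \cite{ChLi2016}, apart from the value of $c$, and adds that two paths sharing an edge run in opposite directions. Some power of a logarithm is necessary in the theorem, because the undirected relaxation has such a gap even for congestion two \cite{AnChGuKhTaZh2010}.

Our starting point is an argument of Gutin, Jones, Sheng and Wahlstr\"om \cite{GuJoShWa2014}, who used it to pack cycles in Euler digraphs. Every cut of an Euler digraph is crossed equally often in both directions, so a vertex ordering with few backward arcs has small cutwidth. We use this argument in two ways. Applied to a minimum cost flow, it gives a subgraph in which every highly connected part is well attached to the terminals. Applied to a family of edge-disjoint paths, it shows that these paths leave about half of each cut of $\bi G$ free in each direction. The second fact lets paths cross without congestion.

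Our second problem comes from optical networks, where colours stand for wavelengths.

\problem{Wavelength Routing Problem (WRP)}
{A strongly connected digraph $D$ and $k\ge 2$ requests.}
{Route all requests and colour the paths, using as few colours as possible, so that paths of equal colour are arc-disjoint.}

\noindent The {\em fractional load} $\lambda^*$ is the least $\lambda\ge 1$ such that one unit of flow can be sent for every request with at most $\lambda$ units on each arc. At least $\lambda^*$ colours are needed. In general digraphs and in undirected graphs, the optimum may exceed the load by a factor of order $\sqrt m$ \cite{AgBaCoRaScSu1996}. How far apart the two can be in symmetric digraphs is a question that goes back to the survey of Beauquier {\em et al.} \cite{BeBeGaHePeVa1997}.

\begin{theorem}\label{thm:main2}
There are a constant $c'$ and a randomized polynomial-time algorithm that, with high probability, solves WRP on a symmetric digraph with $O(\lambda^*\log^{c'}k)$ colours.
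\end{theorem}

For example, a permutation of the vertices of a graph with edge expansion $\beta\le 1$ has $\lambda^*=O(\log n/\beta)$ \cite{LeRa1999}, so $\log^{O(1)}n/\beta$ colours suffice. The bound of Aumann and Rabani \cite{AuRa1995} is $O(\log^2n/\beta^2)$, and in the undirected model $\Omega(1/\beta^2)$ colours can be necessary \cite{RaUp1994}.

It is not enough in these theorems that the digraph is Euler. Take a chessboard of side $\Theta(k)$ and form the union of the boundaries of its black squares, each directed clockwise. This Euler digraph is a version of the swirl of \cite{CaKaKr2024}. At a vertex of degree four the incoming and outgoing arcs alternate, so arc-disjoint paths cannot cross. Place $s_1,\dots,s_k$ on the top side and $t_k,\dots,t_1$ on the bottom side, from left to right, at evenly spaced vertices of degree two. No two requests can be routed together. But if request $i$ goes down, across at its own height, and down again, then every arc is used $O(1)$ times. Thus $\nu^*=\Omega(k)$ and $\lambda^*=O(1)$.

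Both theorems follow from a result on highly connected terminals. For a graph $K$ and a vertex set $U$, let $d_K(U)$ be the number of edges of $K$ with exactly one end in $U$. A multiset $T$ of vertices is {\em $\alpha$-well-linked} in $K$ if
\[
d_K(U)\ge \alpha\min\{|T\cap U|,|T\setminus U|\}\quad\mbox{for every } U,
\]
where elements are counted with multiplicity. This property passes to submultisets of $T$. The following theorem is proved in Section \ref{sec:route}.

\begin{theorem}\label{thm:wl}
There is a constant $c''$ such that the following holds. Let $G$ be a graph with $k\ge 1$ requests whose $2k$ terminals are distinct, have degree one, and form a $\frac12$-well-linked set $X$. Then a randomized polynomial-time algorithm routes an expected number of $\Omega(k/\log^{c''}(2k))$ requests by arc-disjoint paths in $\bi G$.
\end{theorem}

The overall plan, in which each round of a cut-matching game is played in a separate subgraph, is that of \cite{RaZh2010,Chu2016,ChLi2016}. We first pass to a subgraph of locally small cutwidth (Lemma \ref{lem:sparse}). There the path-of-sets theorem of Chekuri and Chuzhoy \cite{ChCh2016} gives a long chain of well-connected subgraphs, and the cutwidth bound forces the chain to be attached to $X$ (Lemma \ref{lem:attach}). We then lay edge-disjoint {\em lanes} along a part of the chain and connect many requests to their ends (Lemmas \ref{lem:lanes} and \ref{lem:entry}). Each lane is used in one direction only. The arcs left over allow almost all lanes of one prescribed set to be joined to lanes of another (Lemma \ref{lem:jump}), and $O(\log^2k)$ such steps let a request change to the lane it needs.

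Section \ref{sec:struct} collects eight lemmas on cuts, orderings and chains. Section \ref{sec:route} proves Theorem \ref{thm:wl}, and Section \ref{sec:main} derives Theorems \ref{thm:main} and \ref{thm:main2} from it. Some open questions are listed in Section \ref{sec:dis}.

We write $[n]=\{1,\dots,n\}$, and $T+T'$ for the sum of two multisets. Subgraphs of $G$ are spanning, unless they are written as induced subgraphs $H[U]$. Paths may consist of a single vertex. The {\em cutwidth} $\cw(K)$ is the minimum, over all vertex orderings, of the largest value of $d_K(P)$ for a prefix $P$. We use the max-flow min-cut theorem and the integrality of flows without further comment.

\section{Structural Results and Polynomial-Time Algorithms}\label{sec:struct}

In this section and the next, $G$, $k$ and $X$ are as in Theorem \ref{thm:wl}. If $k$ is bounded by a constant, it suffices to route one request, so we assume that $k$ is large. We set
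\begin{gather*}
r=\lceil 32\ln(2k)\ln(320k^3)\rceil,\qquad L=4r+1,\qquad \ell=4(L+2),\\
\varepsilon=\frac1{20r},\qquad g=160r,\qquad \gamma=320r^2 .
\end{gather*}

Our first lemma records the balance of cuts in the form we need.

\begin{lemma}\label{lem:balance}
Let $\cal P$ be a family of directed paths in $\bi K$ whose underlying paths are pairwise edge-disjoint. For a vertex set $U$, let $\sigma$ be the number of paths of $\cal P$ starting in $U$ minus the number ending in $U$. Among the arcs of $\bi K$ not used by $\cal P$, at least $(d_K(U)-\sigma)/2$ leave $U$ and at least $(d_K(U)+\sigma)/2$ enter $U$.
\end{lemma}
\begin{proof}
Suppose that $\cal P$ uses $a$ arcs leaving $U$ and $b$ arcs entering $U$. Closing each path by a new arc gives a union of cycles, which crosses the cut equally often in both directions. Hence $a-b=\sigma$. By edge-disjointness, $a+b\le d_K(U)$. The numbers of unused arcs are $d_K(U)-a$ and $d_K(U)-b$, and the bounds follow.\qed
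\end{proof}

Consider the following game on $[n]$, where $n$ is even and $2\le n\le 2k$. In round $t\in[r]$ the first player splits $[n]$ into two halves of equal size. The second player answers with a permutation $\pi_t$ that maps each half onto the other. The {\em walk} of the game is the random process that, in step $t$, stays at its current element $a$ or moves to $\pi_t(a)$, each with probability $1/2$. If one walk starts at every element, then the expected number of walks at any element is always one.

The next lemma is due to Khandekar, Rao and Vazirani \cite{KhRaVa2009} when the $\pi_t$ are involutions, and a directed version was given by Louis \cite{Lou2010}. The Appendix contains a proof of the exact form used here.

\begin{lemma}\label{lem:game}
The first player has a randomized polynomial-time strategy such that, with probability at least $0.9$, the following holds for all $a,b\in[n]$: the walk started at $a$ is at $b$ after $r$ steps with probability at least $1/(2n)$.
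\end{lemma}

We now adapt the cutwidth argument of \cite[Lemma 3]{GuJoShWa2014}. The levels of a dual solution take the place of the acyclic ordering. Feldmann and Marx \cite{FeMa2016} used a related induction to bound the cutwidth of minimal Steiner networks. For disjoint sets $A,B$ of equal size, an {\em $(A,B)$-flow} is a flow in $\bi G$ with supply one at each vertex of $A$, demand one at each vertex of $B$, and at most two units on each arc.

\begin{lemma}\label{lem:cw}
Let $H$ be a subgraph of $G$ and suppose that an $(A,B)$-flow exists. In polynomial time we can find an integral $(A,B)$-flow $f$ that uses no edge in both directions and has the following property. If $H'$ is obtained from $H$ by adding the edges used by $f$, then for every $U$,
\[
\cw(H'[U])\le \cw(H[U])+4d_{H'}(U)+2|A\cap U| .
\]
\end{lemma}
\begin{proof}
Give the arcs of $\bi H$ cost $0$ and all other arcs cost $1$. Let $f$ be an integral $(A,B)$-flow of minimum cost, in which flow on opposite arcs has been cancelled. By duality, there are numbers $y(v)$ such that for every arc $uv$,
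\[
f(uv)>0 \Rightarrow y(v)-y(u)\ge \mathrm{cost}(uv),\qquad
f(uv)<2 \Rightarrow y(v)-y(u)\le \mathrm{cost}(uv).
\]
Call $y(v)$ the level of $v$. Then flow never moves to a lower level, and every edge of $H'$ within a level belongs to $H$. Moreover, every edge of $H'$ between two levels carries at least one unit upwards. For edges of $H$ this follows from the second implication, and for the other edges from the first.

For a number $s$, let $U_s=\{u\in U: y(u)\le s\}$. No flow enters $U_s$ from $U\setminus U_s$. So the flow leaving $U_s$ is at most $h=|A\cap U|+2d_{H'}(U)$, and at most $h$ edges of $H'$ join $U_s$ to $U\setminus U_s$.

Order $U$ by level, and break ties by an optimal ordering of $H[U]$. Consider a prefix, and let $s$ be the level of its last vertex. At most $\cw(H[U])$ edges leaving the prefix lie within level $s$. Every other edge of $H'[U]$ leaving it either joins a level below $s$ to a level at least $s$, or joins a level at most $s$ to a level above $s$. There are at most $h$ edges of each kind.\qed
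\end{proof}

\begin{lemma}\label{lem:sparse}
In polynomial time, and with probability at least $0.9$, we can find a subgraph $H$ of $G$ such that $X$ is $\frac1{4r}$-well-linked in $H$ and
\[
\cw(H[U])\le 4r\,\bigl(d_H(U)+|X\cap U|\bigr)\quad\mbox{for every } U.
\]
\end{lemma}
\begin{proof}
Start with no edges and play the game on $X$. Let $A,B$ be the halves chosen in some round. An $(A,B)$-flow exists, since for every $U$,
\[
|A\cap U|-|B\cap U|\le\min\{|X\cap U|,|X\setminus U|\}\le 2d_G(U).
\]
Add to the current graph the flow given by Lemma \ref{lem:cw}. A path decomposition of this flow matches $A$ with $B$, and we answer with the permutation that swaps matched vertices. Summing the bound of Lemma \ref{lem:cw} over the $r$ rounds gives the cutwidth bound for the final graph $H$.

Assume that the conclusion of Lemma \ref{lem:game} holds. Let $I=X\cap U$, where by symmetry $|I|\le k$, and start one walk at each terminal. In expectation, at least $|I|/4$ walks start in $I$ and end outside $I$. In each step, the expected number of walks leaving $I$ is half the number of matched pairs split by $I$. So at least $|I|/2$ pairs are split in total. The path of each such pair crosses the cut, and each edge lies on at most $2r$ paths. Hence $d_H(U)\ge |I|/(4r)$.\qed
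\end{proof}

We fix this graph $H$. The following is the path-of-sets theorem.

\begin{proposition}[\cite{ChCh2016}]\label{prop:pos}
There are constants $c_1,c_2$ and a randomized polynomial-time algorithm with the following property. Given a graph $J$ of treewidth $t$ and integers $w,\ell>2$ with $t/\log^{c_1}t>c_2w\ell^{48}$, it finds with high probability:
\begin{itemize}
\item disjoint vertex sets $S_1,\dots,S_\ell$ and sets $A_i,B_i\subseteq S_i$ of size $w$, such that any $A'\subseteq A_i$ and $B'\subseteq B_i$ of equal size are joined by $|A'|$ vertex-disjoint paths in $J[S_i]$;
\item for each $i<\ell$, a family of $w$ connecting paths from $B_i$ to $A_{i+1}$, such that all connecting paths are pairwise vertex-disjoint and have no inner vertex in any $S_j$.
\end{itemize}
\end{proposition}

A {\em chain} of width $w$ consists of edge-disjoint subgraphs $K_1,\dots,K_\ell$ of $H$ and multisets $T_0,\dots,T_\ell$ of $w$ vertices each. We require that $T_{i-1}+T_i$ is $\frac12$-well-linked in $K_i$ for each $i$, and that no vertex occurs in $T_0$ more often than its degree in $H$. The elements of $T_{i-1}+T_i$ are the {\em ports} of $K_i$.

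\begin{lemma}\label{lem:chain}
In polynomial time, and with high probability, we can find a chain of width $w$, where $k\ge w\ge k/\log^{O(1)}k$.
\end{lemma}
\begin{proof}
Let $J$ be the line graph of $H$ and let $t$ be its treewidth. There are at most $t+1$ vertices of $J$ whose deletion leaves no component with more than half of the $2k$ pendant edges at $X$. Deleting the corresponding edges from $H$ leaves at most $k$ terminals in each component. Some union of components then has between $k/2$ and $k$ terminals, so $t+1\ge k/(8r)$. As $\ell=O(\log^2k)$, Proposition \ref{prop:pos} applies to $J$ with a value of $w$ in the stated range.

Let $K_i$ consist of the edges in $S_i$ and the edges that are inner vertices of the connecting paths from $B_i$. Form $T_0$ by taking one end of each edge in $A_1$, and $T_\ell$ by taking one end of each edge in $B_\ell$. For $0<i<\ell$, form $T_i$ by taking, for each connecting path from $B_i$, a common end of its last two members.

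A path in $J$ is a connected set of edges of $H$. Hence any submultisets of $T_{i-1}$ and $T_i$ of equal size are joined by that many edge-disjoint paths in $K_i$. Let $a=|T_{i-1}\cap U|$ and $b=|T_i\cap U|$, where by symmetry $a+b\le w$. Then $d_{K_i}(U)\ge\min\{a,w-b\}=a$, and likewise $d_{K_i}(U)\ge b$. So $d_{K_i}(U)\ge(a+b)/2$.\qed
\end{proof}

A chain in an arbitrary graph may be separated from the terminals by a small cut. The cutwidth bound excludes this in $H$.

\begin{lemma}\label{lem:attach}
Let $Y\subseteq X$ and $|Y|\le w$. In polynomial time we can join each vertex of $Y$ to an element of $T_0$ by a path in $H$, so that each edge is used by at most $\gamma$ paths and each element of $T_0$ is the end of at most $\gamma$ paths.
\end{lemma}
\begin{proof}
Let $W$ be a vertex set and let $\delta=d_H(W)+|T_0\cap W|$. It suffices to show that $\gamma\delta\ge|Y\cap W|$. If $|X\cap W|\le k$, this holds because $X$ is $\frac1{4r}$-well-linked.

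Otherwise, the complement $U$ of $W$ has $|X\cap U|\le 4r\delta$. By Lemma \ref{lem:sparse}, $\cw(H[U])\le\kappa$, where $\kappa=20r^2\delta$. Suppose that $\gamma\delta<w$, that is, $\kappa<w/16$. Every vertex of $U$ has degree at most $2\kappa+\delta<w/4$ in $H$, so it occurs in $T_0$ fewer than $w/4$ times. Also $|T_0\cap U|\ge w-\delta\ge w/4$. Hence an optimal ordering of $H[U]$ has a prefix $P$ with $w/4\le|T_0\cap P|\le w/2$. Since $T_0$ is $\frac12$-well-linked, $d_H(P)\ge w/8$. But $d_H(P)\le\kappa+\delta<w/8$, a contradiction. Thus $\gamma\delta\ge w\ge|Y|$.\qed
\end{proof}

The last two lemmas of this section are versions of known tools: the trimming step of Saranurak and Wang \cite{SaWa2019}, and the grouping technique of Chekuri, Khanna and Shepherd \cite{ChKhSh2005}.

\begin{lemma}\label{lem:trim}
Let $T$ be $\frac12$-well-linked in $K$ and let $d_K(U)+|T\cap U|\le b$. In polynomial time we can find $U'\supseteq U$ with $|T\cap U'|\le 4b$ such that $T\setminus U'$ is $\frac18$-well-linked in the graph $K'$ obtained from $K$ by deleting all edges with an end in $U'$.
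\end{lemma}
\begin{proof}
By a minimum cut computation, choose $U'\supseteq U$ minimizing $d_K(U')+|T\cap U'|/4$. Then $|T\cap U'|\le 4b$. It suffices to consider sets $W$ disjoint from $U'$ with $|T\cap W|\le|T\setminus U'|/2$. Let $e$ be the number of edges of $K$ between $W$ and $U'$. Comparing $U'$ with $U'\cup W$ gives $d_{K'}(W)-e\ge-|T\cap W|/4$. Well-linkedness in $K$ gives $d_{K'}(W)+e\ge|T\cap W|/2$. Adding the two yields $d_{K'}(W)\ge|T\cap W|/8$.\qed
\end{proof}

\begin{lemma}\label{lem:group}
Let $T$ be $\frac18$-well-linked in $K$ and let $|T|\ge g$. In polynomial time we can partition $T$ into groups of size at most $3g$ such that every submultiset with at most one element from each group is $(1-\varepsilon)$-well-linked in $K$.
\end{lemma}
\begin{proof}
All of $T$ lies in one component of $K$. Take a rooted spanning tree of it. While at least $g$ elements are ungrouped, choose a lowest vertex $v$ whose subtree holds at least $g$ of them. Collect elements at $v$ and whole subtrees of children of $v$, one at a time, until at least $g$ elements are collected. They form a group of size below $2g$, and we remove the collected subtrees. At the end, add the remaining elements and the remaining tree to the last group. The groups have sizes between $g$ and $3g$, and they lie on pairwise edge-disjoint trees.

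Given $U$, suppose that $x$ of these trees cross the cut, $a$ lie inside $U$, and $b$ lie outside. Then $d_K(U)\ge x$ and $d_K(U)\ge g\min\{a,b\}/8$. One side of the cut contains at most
\[
x+\min\{a,b\}\le(1+8/g)\,d_K(U)=(1+\varepsilon)\,d_K(U)
\]
of the chosen elements, which proves the lemma.\qed
\end{proof}

\section{Proof of Theorem \ref{thm:wl}}\label{sec:route}

We begin by separating the part of $G$ that connects the terminals from the part in which paths are rearranged. Let $C_1,\dots,C_L$ be edge-disjoint subgraphs of $G$. A {\em lane} consists of vertices $v_0,\dots,v_L$ and, for each $i\in[L]$, a path in $C_i$ with ends $v_{i-1}$ and $v_i$. We call $v_0$ and $v_L$ its {\em left} and {\em right} ends. Fix a chain from Lemma \ref{lem:chain}, and put
\[
q=\lfloor w/(65g)\rfloor,\qquad \mu=1/(12\gamma).
\]

\begin{lemma}\label{lem:lanes}
In polynomial time we can find edge-disjoint subgraphs $O,C_1,\dots,C_L$ of $G$, a family of $2q$ pairwise edge-disjoint lanes, and a set $M$ of at least $q/2$ requests with the following properties.
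\begin{enumerate}
\item For each $i\in[L]$, the multiset of the vertices $v_{i-1}$ and $v_i$ of all lanes is $(1-\varepsilon)$-well-linked in $C_i$.
\item Let $Z$ be the multiset of all left and right ends, and let $Y$ be the set of terminals of $M$. Then $d_O(W)+|Z\cap W|\ge\mu|Y\cap W|$ for every $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose any $q$ requests and join their $2q$ terminals to $T_0$ by the paths of Lemma \ref{lem:attach}. These paths may run through all the $K_i$, so we first shorten them.

\smallskip\noindent{\em Shortening the paths.}
Let $\phi_i(W)=d_{K_i}(W)+|(T_{i-1}+T_i)\cap W|$. For each $i\in[\ell]$ we maintain a multiset $I_i$, initially empty, with $|I_i\cap W|\le\phi_i(W)$ for all $W$. Equivalently, the elements of $I_i$ are joined to distinct ports of $K_i$ by edge-disjoint paths in $K_i$. By submodularity, the sets $W$ for which equality holds are closed under union. Let $U_i$ be the largest one; it can be found by a flow computation. A vertex can be added to $I_i$ exactly when it lies outside $U_i$, and adding it does not shrink $U_i$.

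Treat the $2q$ paths one at a time. Follow the current path from its terminal to the first vertex $v$ that lies outside $U_i$ for some $i$. Cut the path at $v$, add $v$ to $I_i$ for one such $i$, and say that the terminal {\em lands} in $K_i$. If there is no such vertex, keep the whole path and say that the terminal lands in $K_1$. At the end, for every $i$, each edge of a shortened path has an end in $U_i$, and $\phi_i(U_i)\le|I_i|\le 2q$.

Divide $K_1,\dots,K_\ell$ into four blocks of $L+2$ consecutive graphs. The {\em interior} of a block omits its first and last graph. Each request has landings in at most two interiors. So some interior $K_{a+1},\dots,K_{a+L}$ contains no landing of at least $q/2$ of the requests, and we let $M$ be the set of these requests. Let $O$ be the union of the shortened paths and all $K_i$ with $i\le a$ or $i>a+L$. For $i\in[L]$, let $C_i$ be obtained by applying Lemma \ref{lem:trim} to $K_{a+i}$, its ports, and $U_{a+i}$. Then $C_i$ is edge-disjoint from $O$, and all but at most $8q$ ports of $K_{a+i}$ survive.

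\smallskip\noindent{\em Choosing the lanes.}
Partition the surviving ports of each $C_i$ by Lemma \ref{lem:group}. For $0\le i\le L$ we choose $4q$ elements of $T_{a+i}$, forming a multiset $T'_i$. We do so greedily, so that the elements of $T'_{i-1}+T'_i$ survive in $C_i$ and lie in different groups of $C_i$. When an element is chosen, at most two graphs $C_i$ impose restrictions, and each excludes at most $8q+3g\cdot 8q$ elements. This excludes fewer than $w$ elements in total, so the choice is possible. Now $T'_{i-1}+T'_i$ is $(1-\varepsilon)$-well-linked in $C_i$.

For any $U$, put $y=|T'_{i-1}\setminus U|+|T'_i\cap U|$. Then
\[
d_{C_i}(U)+y\ge(1-\varepsilon)(4q-y)+y\ge(1-\varepsilon)4q .
\]
So $C_i$ has at least $(1-\varepsilon)4q$ edge-disjoint paths between distinct elements of $T'_{i-1}$ and distinct elements of $T'_i$. Concatenating these paths gives at least $(1-\varepsilon L)4q\ge 2q$ lanes, and we keep $2q$ of them. Property 1 holds.

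\smallskip\noindent{\em Verifying Property 2.}
Let $Y_1$ be the set of terminals in $Y$ that land in $K_1,\dots,K_a$. Let $Z_1$ be the multiset of left ends, let $P=T_0+\dots+T_a$, and let $d=d_O(W)$. Extend the shortened paths by the paths from the multisets $I_i$ to the ports. This joins each vertex of $Y_1$ to an element of $P$ within $O$, and uses each edge and each element of $P$ at most $\gamma+2$ times. Hence
\[
|Y_1\cap W|\le(\gamma+2)(d+|P\cap W|).
\]
For each $i\le a$, choose a side of the cut that contains at most $2d_{K_i}(W)$ ports of $K_i$, and call it the small side for $i$. There are three cases.
\begin{itemize}
\item If $W$ is the small side for all $i$, then $|P\cap W|\le 2d$.
\item If the complement of $W$ is the small side for all $i$, then $|Z_1\cap W|+2d\ge 2q\ge|Y_1|$.
\item Otherwise the small sides differ for some $i$ and $i+1$. Then $2d\ge|T_i|=w\ge|Y_1|$.
\end{itemize}
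In every case $|Y_1\cap W|\le 3(\gamma+2)(d+|Z_1\cap W|)$. The same argument applies to $Y\setminus Y_1$ and the right ends. Adding the two inequalities, and using $6(\gamma+2)\le 12\gamma$, gives Property 2.\qed
\end{proof}

Next we connect requests to lanes. This is the first use of Lemma \ref{lem:balance}.

\begin{lemma}\label{lem:entry}
In polynomial time we can find $M'\subseteq M$ with $|M'|\ge\mu^2q/28$ and, for each $(s,t)\in M'$, a path from $s$ to an end of a lane (the {\em entry}) and a path from an end of a lane (the {\em exit}) to $t$. All these paths are arc-disjoint paths in $\bi O$, and different requests use different lanes.
\end{lemma}
\begin{proof}
Obtain $O^+$ from $O$ by adding a vertex $z$ and one edge from $z$ to each element of $Z$. By Property 2, $d_{O^+}(W)\ge\mu|Y\cap W|$ whenever $z\notin W$. Hence at least $\mu|M|$ of the sources of $M$ are joined to $z$ by edge-disjoint paths. Direct these paths towards $z$, and let $Y'$ be the set of sinks of the corresponding requests.

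If $z\notin W$, then none of the paths ends in $W$. By Lemma \ref{lem:balance}, at least $d_{O^+}(W)/2\ge\mu|Y'\cap W|/2$ unused arcs enter $W$. So the unused arcs contain arc-disjoint paths from $z$ to at least $\mu|Y'|/2\ge\mu^2q/4$ distinct vertices of $Y'$.

Deleting $z$ gives an entry and an exit for each of these requests. Each element of $Z$ is at most one entry and at most one exit. Thus each request shares a lane with at most six others, and a greedy choice keeps at least a seventh of the requests.\qed
\end{proof}

Now keep only some $n$ of the lanes, and direct each of them from left to right or from right to left. Call an arc of $\bi{C_i}$ {\em free} if none of these directed lanes uses it. A {\em jump} in $C_i$ from a lane $a$ to a lane $b$ is a directed path of free arcs that starts on the path of $a$ in $C_i$ and ends on the path of $b$ in $C_i$.

\begin{lemma}\label{lem:jump}
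Let $A$ and $B$ be disjoint sets of the $n$ lanes with $|A|=|B|$, and let $i\in[L]$. In polynomial time we can find at least $|A|-\varepsilon n/2$ arc-disjoint jumps in $C_i$ from distinct lanes of $A$ to distinct lanes of $B$.
\end{lemma}
\begin{proof}
Identify each lane with its path in $C_i$. Form a network from the free arcs, each of capacity one. Each lane of $A$ supplies one unit, which may start at any of its vertices. Each lane of $B$ absorbs one unit, which may end at any of its vertices. The cut defined by a vertex set $U$ has capacity equal to the sum of three terms: the number of free arcs leaving $U$, the number of lanes of $A$ not contained in $U$, and the number of lanes of $B$ meeting $U$.

Suppose that, of the $n$ lanes, $n_1$ have both ends in $U$, $n_0$ have neither end in $U$, and $x$ have exactly one end in $U$. By Property 1, and since $x+2\min\{n_0,n_1\}\le n$,
\[
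d_{C_i}(U)\ge(1-\varepsilon)(x+2\min\{n_0,n_1\})\ge x+2\min\{n_0,n_1\}-\varepsilon n .
\]
We have $\sigma\le x$ in Lemma \ref{lem:balance}, however the lanes are directed. So at least $\min\{n_0,n_1\}-\varepsilon n/2$ free arcs leave $U$.

Let $a\le n_1$ be the number of lanes of $A$ with both ends in $U$, and let $b\le n_0$ be the number of lanes of $B$ with neither end in $U$. The capacity of the cut is at least
\[
\min\{a,b\}-\varepsilon n/2+(|A|-a)+(|B|-b)=2|A|-\max\{a,b\}-\varepsilon n/2 ,
\]
which is at least $|A|-\varepsilon n/2$. An integral maximum flow gives the jumps.\qed
\end{proof}

We can now assemble the routing. The choice of a random intermediate lane below is the two-phase method of Valiant \cite{Val1982}.

\medskip
\noindent{\bf Theorem} \ref{thm:wl}
{\em Let $G$ be a graph with $k\ge1$ requests whose $2k$ terminals are distinct, have degree one, and form a $\frac12$-well-linked set. Then a randomized polynomial-time algorithm routes an expected number of $\Omega(k/\log^{c''}(2k))$ requests by arc-disjoint paths in $\bi G$, for an absolute constant $c''$.}

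\begin{proof}
Apply Lemmas \ref{lem:sparse}, \ref{lem:chain}, \ref{lem:lanes} and \ref{lem:entry}. We have $|M'|\ge k/\log^{O(1)}k$. If the entry and the exit of a request lie on the same lane, the request can be routed along that lane. If this happens for at least half of $M'$, we are done.

Otherwise, after exchanging left and right if necessary, we can select an even number $p\ge|M'|/4-1$ of requests whose entries are left ends and whose exits lie on other lanes. Keep only their $n=2p$ lanes. Direct the {\em entry lanes} from left to right, and direct each {\em exit lane} towards its exit. Number the entry lanes by $[p]$, and give each request the number of its entry lane.

We use Lemma \ref{lem:jump} once in each $C_i$. Each time we complete its jumps to a bijection from $A$ to $B$ by adding at most $\varepsilon p$ {\em fake} jumps. There are at most $\varepsilon pL\le p/4$ fake jumps in total.

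\smallskip\noindent{\em Choosing the jumps.}
In $C_L$, take jumps from the entry lanes to the exit lanes. Let $\tau(a)$ be the entry lane whose jump leads to the exit lane of request $a$. Then $\tau$ is a permutation of $[p]$.

For $t\in[2r]$, call the pair $C_{2t-1},C_{2t}$ {\em stage} $t$. Given halves $A,B$ of $[p]$, we take jumps from $A$ to $B$ in $C_{2t-1}$ and from $B$ to $A$ in $C_{2t}$. They define a permutation $\pi_t$ that maps each half onto the other. A path that reaches stage $t$ on lane $a$ can pass through it along lane $a$. If the jump from $a$ is not fake, it can instead follow $a$ to the start of this jump, take the jump, and continue along $\pi_t(a)$. Two such passages are arc-disjoint if they have no lane in common.

The halves are chosen by playing the game of Lemma \ref{lem:game} twice. The first game uses stages $1,\dots,r$ with the answers $\pi_1,\dots,\pi_r$. The second uses stages $2r,\dots,r+1$, in this order, with the answers $\pi_{2r}^{-1},\dots,\pi_{r+1}^{-1}$. With probability at least $1/2$, both games and the earlier randomized steps succeed, and we assume that they do.

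\smallskip\noindent{\em Choosing the routes.}
Independently for each request $a$, pick $b\in[p]$ uniformly at random. Sample the walk of the first game from $a$, conditioned on ending at $b$. Sample the walk of the second game from $\tau(a)$, also conditioned on ending at $b$, and reverse it. These conditional walks can be sampled by dynamic programming. Together they describe a passage through all $2r$ stages from lane $a$ to lane $\tau(a)$. Precede it by the path from the source of the request to its entry. Continue it along lane $\tau(a)$, the jump in $C_L$, the exit lane, and the path from the exit to the sink. We call the result the {\em route} of $a$.

By Lemma \ref{lem:game}, each trajectory of either walk is chosen with at most $(1/p)/(1/(2p))=2$ times its unconditional probability. Consequently, the expected number of routes on a given entry lane at a given stage boundary is at most $2$. Also, the expected number of routes taking a given jump is at most $1$. So in expectation at most $p/4$ routes take a fake jump, and at most $4$ routes use a given entry lane within a given stage.

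Say that two routes {\em conflict} if they use a common entry lane within some stage. Routes that do not conflict and take no fake jump are arc-disjoint. Indeed, we have seen this within the stages, and outside them it follows from Lemma \ref{lem:entry} and the fact that $\tau$ is a permutation. The exit lanes cause no overlap, because each belongs to one request and jumps use only free arcs.

Make each request {\em active} independently with probability $1/(32r)$. Keep an active request if its route takes no fake jump and conflicts with no other active route. A route uses at most two entry lanes in each of the $2r$ stages. So, given the route of a request, it conflicts with another active route with probability at most $4r\cdot 4/(32r)=1/2$. The expected number of requests kept is therefore at least
\[
\frac{3p}{4}\cdot\frac1{32r}\cdot\frac12\ \ge\ \frac{k}{\log^{O(1)}k}.
\]
Their routes are arc-disjoint directed walks, and each can be shortened to a path.\qed
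\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:main2}}\label{sec:main}

We use the well-linked decomposition of Chekuri, Khanna and Shepherd \cite{ChKhSh2005}, in the form stated by Chuzhoy \cite{Chu2016}. The undirected relaxation is defined like the directed one, with capacity one on each edge.

\begin{proposition}[\cite{ChKhSh2005,Chu2016}]\label{prop:cks}
Let $G$ be a graph with $k\ge2$ requests whose terminals are distinct and have degree one, and let $\nu$ be the optimum of the undirected relaxation. In polynomial time we can find vertex-disjoint induced subgraphs $G_j$ of $G$ and sets $M_j$ of requests with terminals in $G_j$ such that $\sum_j|M_j|=\Omega(\nu/\log^2k)$, and every matching on the terminals of $M_j$ can be routed fractionally in $G_j$ with at most two units on each edge.
\end{proposition}

The last condition implies that the terminals of $M_j$ are $\frac12$-well-linked in $G_j$.

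\medskip
\noindent{\bf Theorem} \ref{thm:main}
{\em On symmetric digraphs, a randomized polynomial-time algorithm routes with high probability $\Omega(\nu^*/\log^ck)$ requests by arc-disjoint paths.}

\begin{proof}
Let the digraph be $\bi G$. Move each terminal of each request to a new pendant vertex. This changes neither the routable sets of requests nor $\nu^*$. Halving a fractional solution in $\bi G$ gives a solution of the undirected relaxation, so $\nu\ge\nu^*/2$. Apply Proposition \ref{prop:cks}, and then apply Theorem \ref{thm:wl} to each $G_j$ with $M_j\ne\emptyset$. The paths found in different subgraphs are disjoint. Their expected number is at least $\nu^*/\rho$, where $\rho=O(\log^{c''+2}k)$.

No run routes more than $\nu^*$ requests. Hence a run routes at least $\nu^*/(2\rho)$ requests with probability at least $1/(2\rho)$. The best of polynomially many independent runs does so with high probability.\qed
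\end{proof}

\noindent{\bf Theorem} \ref{thm:main2}
{\em On symmetric digraphs, a randomized polynomial-time algorithm solves WRP with high probability using $O(\lambda^*\log^{c'}k)$ colours.}

\begin{proof}
Suppose that $k'\ge 2$ requests are still uncoloured. Dividing their flows by $\lambda^*$ gives a solution of value $k'/\lambda^*$ to the relaxation of MADP. By Theorem \ref{thm:main}, we can route at least $k'/(\rho'\lambda^*)$ of them by arc-disjoint paths, where $\rho'=O(\log^ck)$. Give these paths a new colour and repeat. After $\lceil\rho'\lambda^*\ln k\rceil$ rounds at most one request remains, and it receives a colour of its own. Each round colours at least one request, so the running time is polynomial.\qed
\end{proof}

\section{Discussions}\label{sec:dis}

Our results determine the gap of both relaxations on symmetric digraphs only up to a polylogarithmic factor. The exponents $c$ and $c'$ are large, mainly because Proposition \ref{prop:pos} loses a factor of $\ell^{48}$ and we need $\ell=\Theta(\log^2k)$. We use only edge-disjointness of the graphs in a chain, so a direct construction of chains might give much smaller exponents. We do not know whether the algorithms can be derandomized, or whether Theorem \ref{thm:main} holds for requests with arbitrary profits.

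The chessboard example shows that the bound of Theorem \ref{thm:main} fails on Euler digraphs in general. Does it hold for all Euler digraphs when each arc may be used twice? Lemma \ref{lem:balance} has a natural analogue for a doubled Euler digraph. However, our lanes come from undirected paths, and in an Euler digraph they would have to follow the given directions.

\section*{Appendix: Proof of Lemma \ref{lem:game}}

\noindent{\bf Lemma \ref{lem:game}}
{\em The first player has a randomized polynomial-time strategy such that, with probability at least $0.9$, the following holds for all $a,b\in[n]$: the walk started at $a$ is at $b$ after $r$ steps with probability at least $1/(2n)$.}

\medskip
\noindent{\bf Proof}
We follow the potential argument of \cite{KhRaVa2009}. At a given time, let $P_b\in\mathbb{R}^n$ be the vector whose $a$th entry is the probability that the walk from $a$ is at $b$, minus $1/n$. Then $\sum_bP_b=0$. Put $\Phi=\sum_b\|P_b\|^2$, so that initially $\Phi=n-1$. An answer $\pi$ replaces $P_{\pi(b)}$ by $(P_b+P_{\pi(b)})/2$ for all $b$, and this decreases $\Phi$ by
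\[
\frac14\sum_b\|P_b-P_{\pi(b)}\|^2 .
\]

The first player picks $\xi\in\{-1,1\}^n$ uniformly at random, computes $u_b=\langle P_b,\xi\rangle$, and splits $[n]$ at a median $\eta$ of these numbers. For every answer $\pi$, the numbers $u_b$ and $u_{\pi(b)}$ lie weakly on opposite sides of $\eta$. Since $\sum_bu_b=0$,
\[
\sum_b(u_b-u_{\pi(b)})^2\ge 2\sum_b(u_b-\eta)^2\ge 2\sum_bu_b^2 .
\]
By Hoeffding's inequality and a union bound, with probability at least $1-n^{-2}$ all pairs $a,b$ satisfy $(u_a-u_b)^2\le 8\ln n\,\|P_a-P_b\|^2$. On this event $\Phi$ decreases by at least $\sum_bu_b^2/(16\ln n)$.

The sum $\sum_bu_b^2$ has expectation $\Phi$ and never exceeds $n\Phi$. So the event contributes at least $(1-1/n)\Phi\ge\Phi/2$ to this expectation. As $\Phi$ never increases, each round multiplies its expectation by at most $1-1/(32\ln n)$.

Since $n\le 2k$, we have $r\ge 32\ln n\,\ln(40n^3)$. After $r$ rounds the expectation of $\Phi$ is therefore at most $1/(40n^2)$. By Markov's inequality, $\Phi\le 1/(4n^2)$ with probability at least $0.9$. In that case every entry of every $P_b$ is at least $-1/(2n)$, as required.\qed

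\end{document}
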